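\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{ltree}{Threshold Decision Trees}
\newtheorem*{polypart}{Polyhedral Partitions}
\newtheorem*{realcc}{Real Communication}
\newcommand{\SP}{\mathsf{SP}}
\newcommand{\CP}{\mathsf{CP}}
\newcommand{\Ts}{\mathsf{Ts}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}

\title{Tight Depth Bounds for Stabbing Planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Beame et al.\ introduced the Stabbing Planes proof system and showed that it refutes bounded-degree Tseitin formulas in depth $O(\log^2 n)$ and size $n^{O(\log n)}$. We show that this depth is optimal: the Tseitin formula on the $n\times n$ torus requires depth $\Omega(\log^2 n)$, where the previous lower bound for Tseitin formulas was $\Omega(\log n)$. The size is also optimal, up to the constant in the exponent, among all refutations of depth at most $n^{1/50}$. The same argument gives superpolynomial lower bounds for Tseitin formulas in tree-like Cutting Planes, and in dag-like Cutting Planes with line space $n^{o(1)}$. Finally, we give $3$-CNF formulas with $N$ variables and $O(N)$ clauses that require Stabbing Planes depth $\Omega(N)$. This removes the $\log^2 N$ loss from the lower bound of Beame et al.\ and matches the trivial upper bound. All of these bounds allow arbitrary coefficients. The size of Tseitin refutations of unrestricted depth remains open.
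\end{abstract}

\section{Introduction}

An integer programming solver certifies that a polytope has no integer points by cutting it into pieces until every piece is empty. The \emph{Stabbing Planes} system ($\SP$) of Beame, Fleming, Impagliazzo, Kolokolova, Pankratov, Pitassi and Robere~\cite{BFI} records such a computation as a binary tree. Each node picks an integer linear form $ax$ and an integer $b$, and continues separately with $ax\le b-1$ and with $ax\ge b$.

The first evidence for the strength of $\SP$ came from the \emph{Tseitin formulas}, which assert that a graph has a subgraph with an odd number of odd-degree vertices. The refutation in~\cite{BFI} is a binary search for a violated vertex. It has $O(\log n)$ rounds, and each round spends $O(\log n)$ queries to learn the exact value of a cut, although it uses only the parity of that value. It is natural to suspect that this is wasteful, and Beame et al.\ asked whether the resulting size $n^{O(\log n)}$ can be made polynomial.

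We show that nothing can be saved in the depth, and that nothing can be saved in the size unless the proof is polynomially deep. Let $\Ts_n$ be a Tseitin formula on the $n\times n$ torus.

\begin{thm}\label{thm:tseitin}
Every $\SP$ refutation of $\Ts_n$ has depth $\Omega(\log^2 n)$. Every $\SP$ refutation of $\Ts_n$ that queries at most $n^{1/50}$ distinct linear forms on each root-to-leaf path has size $n^{\Omega(\log n)}$.
\end{thm}

Both bounds are attained by the refutation in~\cite{BFI}. The proof uses only the way in which a refutation partitions the Boolean cube, so it applies to Cutting Planes ($\CP$) as well.

\begin{thm}\label{thm:cp}
Every tree-like $\CP$ refutation of $\Ts_n$ has length $n^{\Omega(\log n)}$. Every $\CP$ refutation of $\Ts_n$ of length $s$ and line space $\ell$ satisfies $\log s\cdot\log(\ell+1)=\Omega(\log^2 n)$. Both statements hold for semantic $\CP$.
\end{thm}

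In particular, a $\CP$ refutation of $\Ts_n$ of polynomial length must keep $n^{\Omega(1)}$ inequalities in memory.

We then turn to worst-case depth. Every unsatisfiable CNF formula on $N$ variables has a refutation of depth $N$, and Beame et al.\ proved a lower bound of $\Omega(N/\log^2N)$. We close this gap.

\begin{thm}\label{thm:linear}
There is a family of unsatisfiable $3$-CNF formulas with $N$ variables and $O(N)$ clauses for which, under a suitable partition of the variables, finding a falsified clause takes $\Omega(N)$ rounds of real communication. These formulas require $\SP$ depth $\Omega(N)$ and tree-like $\CP$ length $2^{\Omega(N)}$.
\end{thm}

We do not settle whether $\Ts_n$ has polynomial-size $\SP$ refutations of unrestricted depth. Section~\ref{sec:conclusion} explains why our method cannot.

\subsection{Related Work}

\paragraph{Tseitin Formulas.}
Dadush and Tiwari~\cite{DT} translated the refutations of~\cite{BFI} into $\CP$ refutations of quasipolynomial size. Fleming et al.~\cite{FGI} extended this to linear systems over finite fields, and proved linear depth lower bounds for Tseitin formulas in semantic $\CP$. For $\SP$, the strongest lower bounds that we know of are due to Dantchev, Galesi, Ghani and Martin~\cite{DGGM}: depth $\Omega(\log n)$ and slightly superlinear size on the grid. Two-party communication cannot give more than logarithmic depth, because two players can find a violated vertex with $O(\log n)$ bits. We know of no earlier superpolynomial lower bound for Tseitin formulas in tree-like $\CP$.

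\paragraph{Other Formulas.}
Gl\"aser and Pfetsch~\cite{GPf} proved superpolynomial size lower bounds for unrestricted $\SP$ by interpolation, on other formulas. The depth bound in~\cite{BFI} loses one logarithm in the randomized communication lower bound of G\"o\"os and Pitassi~\cite{GP}, and another in evaluating inequalities. Riazanov, Sofronova, Sokolov and Yuan~\cite{RSSY} proved a linear randomized bound for random $O(\log N)$-CNFs. This gives $\SP$ depth $\Omega(N/\log N)$ for formulas of logarithmic width.

\paragraph{Techniques.}
The proof of Theorem~\ref{thm:tseitin} compares inputs with one violated vertex to inputs with more. This idea comes from work on Tseitin formulas in communication complexity~\cite{GP,GJW}, and goes back to Razborov's corruption argument~\cite{Raz}. Our Fourier estimates follow the method of Hal\'asz~\cite{Hal} and inverse Littlewood--Offord theory~\cite{TV}. The step of dilating by two is related to an entropy inequality of Green, Manners and Tao~\cite{GMT}.

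Theorem~\ref{thm:linear} combines two known tools. The first is the partition of monotone matrices into rectangles by Chattopadhyay, Lovett and Vinyals~\cite{CLV}. The second is the lifting of an algebraic lower bound through a constant-size gadget, as in Pitassi and Robere~\cite{PR} and Sherstov~\cite{She}; we apply it to the standard dual witness for Tseitin formulas~\cite{Gri}.

\subsection{Organization}
Section~\ref{sec:prelim} reduces refutations to partitions of the cube. Section~\ref{sec:tseitin} proves Theorems~\ref{thm:tseitin} and~\ref{thm:cp}, and Section~\ref{sec:linear} proves Theorem~\ref{thm:linear}.

\section{Preliminaries}\label{sec:prelim}

Logarithms are to base $2$. A CNF formula is encoded by the inequalities $0\le x_i\le1$ and one inequality per clause. An \emph{$\SP$ refutation} is a binary tree in which the two edges leaving each internal node are labelled $ax\le b-1$ and $ax\ge b$, with $a$ and $b$ integral. At each leaf, the formula and the inequalities on the path must have no common real solution. Its \emph{size} is the number of nodes.

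A \emph{semantic $\CP$ refutation} derives $0\ge1$ from the formula, where each new inequality follows over $\{0,1\}^N$ from at most two earlier ones. This includes ordinary $\CP$. To measure space, we write a refutation of \emph{length} $s$ as a sequence of $s$ sets of inequalities, called configurations. The first is empty and the last contains $0\ge1$. Each step erases any inequalities and adds one, which is either an axiom or is derived from the previous configuration. The \emph{line space} is the size of the largest configuration.

Given a graph $(V,E)$ and labels $\lambda\colon V\to\{0,1\}$ of odd sum, the \emph{Tseitin formula} is the CNF encoding of the equations $\bigoplus_{e\ni v}x_e=\lambda(v)$ for $v\in V$. An assignment \emph{violates} $v$ if it falsifies the equation of $v$. In a connected graph, every set of odd size is the set of violated vertices of some assignment. The formula $\Ts_n$ is taken on the torus $\Z_n\times\Z_n$, with any such labels.

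\begin{ltree}
A threshold decision tree queries linear inequalities about $x\in\{0,1\}^N$. It \emph{solves} an unsatisfiable CNF formula if, for every $x$, the leaf reached by $x$ names a clause that $x$ falsifies.
\end{ltree}

\begin{lem}[\cite{BFI,IPU}]\label{lem:trees}
Let $F$ be a CNF formula on $N$ variables.
\begin{itemize}
\item[(i)] An $\SP$ refutation of $F$ becomes a threshold decision tree solving $F$ after a tree of depth $O(\log N)$ with $O(N)$ leaves is attached to each leaf.
\item[(ii)] A tree-like semantic $\CP$ refutation of $F$ with $s$ lines gives a threshold decision tree of depth $O(\log s)$ solving $F$.
\end{itemize}
\end{lem}

For (i), each leaf has a Farkas certificate with at most $N+2$ terms, and binary search on its partial sums finds a violated term. For (ii), one repeatedly queries a line that splits the remaining proof tree in a balanced way.

\begin{polypart}
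An \emph{$(S,D)$-partition} for a Tseitin formula is a partition of $\{0,1\}^E$ into at most $S$ nonempty \emph{cells}. Each cell is the set of Boolean solutions of at most $D$ linear inequalities, and is \emph{labelled} by a vertex that all of its points violate.
\end{polypart}

Besides the Chernoff bound and Pinsker's inequality, we use two classical facts.
\begin{itemize}
\item \emph{Muroga's bound}~\cite{Mur}. Every linear inequality is equivalent over $\{0,1\}^N$ to one whose coefficients and constant term are integers of magnitude $2^{O(N\log N)}$.
\item \emph{The Littlewood--Offord--Erd\H{o}s bound}~\cite{Erd}. If $h$ reals each have magnitude at least $\tau>0$, then the sum of a uniformly random subset of them lies in any fixed interval of length $\tau$ with probability $O(h^{-1/2})$.
\end{itemize}

\section{Lower Bounds for the Tseitin Formulas}\label{sec:tseitin}

Theorems~\ref{thm:tseitin} and~\ref{thm:cp} follow from a statement about partitions.

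\begin{thm}\label{thm:partition}
Every $(S,n^{1/40})$-partition for $\Ts_n$ has $S=n^{\Omega(\log n)}$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:tseitin}]
Apply Lemma~\ref{lem:trees}(i) to a refutation of size $s$ with at most $n^{1/50}$ forms on each path. Of the inequalities on a path that share a linear form, only the strongest upper bound and the strongest lower bound are needed. So the leaves give an $(O(n^2s),\,2n^{1/50}+O(\log n))$-partition, and $s=n^{\Omega(\log n)}$. A refutation of depth $d\le n^{1/50}$ meets this hypothesis and has $s\le2^{d+1}$. Hence $d=\Omega(\log^2n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cp}]
We may assume that $\log s\le\log^2n$. For a tree-like refutation, Lemma~\ref{lem:trees}(ii) gives an $(s^{O(1)},O(\log s))$-partition, and Theorem~\ref{thm:partition} applies.

Now consider line space $\ell$. A refutation must use a clause of every vertex, so $s\ge n^2$, and we may therefore assume that $\ell\le n^{1/50}$. Given $x$, use binary search to find a configuration that $x$ satisfies and whose successor it does not. The inequality added at that step is an axiom falsified by $x$. We test a configuration by querying its inequalities until one fails, so each test has at most $\ell+1$ outcomes. This gives an $((\ell+1)^{\lceil\log s\rceil},\,\ell\lceil\log s\rceil)$-partition, and Theorem~\ref{thm:partition} applies again.
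\end{proof}

We first outline the proof of Theorem~\ref{thm:partition}. Take a random assignment that violates only one vertex $v$, so that its cell is labelled $v$. Flipping random paths creates further violations, among which $v$ is hidden. The new assignment is therefore unlikely to lie in a cell labelled $v$. On the other hand, if there are only $n^{O(k)}$ cells, then a typical point is close to the boundary of its cell in only $O(k)$ directions. We show that the flips can then be compensated, keeping the point in its cell, at a cost of only $2^{O(k)}$ in probability. These two facts conflict when $k$ is a small multiple of $\log n$.

Throughout, $n$ is large and
\[
r=\lfloor n^{1/40}\rfloor,\qquad k=\Big\lfloor\frac{\log r}{5600}\Big\rfloor,\qquad t=2r,\qquad q=r^{14},\qquad m=qr^2 .
\]
Suppose for contradiction that $\Ts_n$ has an $(r^k,r)$-partition. Let $N=2n^2$ be the number of edges. By Muroga's bound, we can write every inequality of a cell as $f(x)>0$, where $f(x)=b_f\cdot x-c_f$ and $1/2\le f(x)\le2^{N^2}$ on that cell.

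\subsection{Hiding the Violated Vertex}

For distinct $i,j\in\Z_n$, the \emph{gadget} $(i,j)$ consists of four edge-disjoint paths from $(i,i)$ to $(j,j)$. Two of them follow row $i$ to $(i,j)$ and then column $j$, one moving in the positive direction and the other in the negative direction. The other two follow column $i$ and then row $j$ in the same way. If $i=j$, all four paths are empty. Gadgets with no common index have no common edge.

Choose $v$ uniformly among the diagonal vertices $(i,i)$. Choose $x^0$ uniformly among the assignments that violate only $v$. To a path we associate the vector $p\in\R^E$ that equals $1-2x^0_e$ on each of its edges $e$, and $0$ elsewhere. Adding $p$ to $x^0$ flips the path. A \emph{state} of a gadget with vectors $p_1,\dots,p_4$ is a sum $\sum_l\omega_lp_l$ with $\omega\in\{0,1\}^4$. It is \emph{even} or \emph{odd} according to the parity of $\sum_l\omega_l$.

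Choose $m$ gadgets independently and uniformly from $\Z_n^2$. For the $i$th gadget, let $\xi_i$ be a uniform even state. Independently, let $\zeta_i$ be a uniform odd state if $i\le t$, and a uniform even state if $i>t$. Put
\[
x=x^0+\sum_{i=1}^m\xi_i,\qquad y=x^0+\sum_{i=1}^m\zeta_i .
\]
There is a \emph{collision} if the $2m$ indices of the gadgets and the index of $v$ are not all distinct. This has probability $O(m^2/n)=o(1)$. If there is no collision, then $x$ and $y$ are Boolean, and $x$ violates only $v$. Let $\mathcal H$ be the event that there is no collision and the cell of $y$ is labelled $v$.

\begin{lem}\label{lem:hide}
$\Pr[\mathcal H]\le1/(2t+1)$.
\end{lem}
\begin{proof}
Condition on there being no collision. Then $v$ and the endpoints of the first $t$ gadgets form a uniform tuple of $2t+1$ distinct diagonal vertices. Let $T$ be the set of these vertices. Given the tuple, $y$ is uniform among the assignments whose set of violated vertices is $T$, and this distribution depends only on $T$. So, given $y$, the vertex $v$ is uniform in $T$.
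\end{proof}

\emph{From now on we fix $v$ and $x^0$}, and show that $\mathcal H$ is much more likely than this for every such choice.

\subsection{Most Points Have Room in Their Cells}

We classify points by their approximate slacks. Fix a shift $\varphi\in[0,1)$. The \emph{type} $\Gamma(z)$ of a Boolean point $z$ consists of its cell and the integers $\lfloor\log f(z)+\varphi\rfloor$, one for each inequality $f$ of that cell. There are at most $r^k(N^2+3)^r=2^{O(r\log r)}$ types.

Call $z$ \emph{stable} if each number $\log f(z)+\varphi$ is at distance at least $r^{-3/2}$ from $\Z$. For a uniform $\varphi$, any given point is unstable with probability at most $2r^{-1/2}$. So we can choose $\varphi$ such that $x$ is Boolean and stable with probability $1-o(1)$.

A type $\Gamma=\Gamma(z)$ determines widths $\sigma_f$ and a Gaussian kernel $\kappa_\Gamma$:
\[
\sigma_f=\frac{2^{\lfloor\log f(z)+\varphi\rfloor-\varphi}}{r^2}\in\Big(\frac{f(z)}{2r^2},\frac{f(z)}{r^2}\Big],
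\qquad
\kappa_\Gamma(d)=\exp\Big(-\frac12\sum_f\frac{(b_f\cdot d)^2}{\sigma_f^2}\Big).
\]
If $\kappa_\Gamma(z'-z)\ge e^{-\sqrt r}$, then $|f(z')-f(z)|\le\sqrt2\,r^{-7/4}f(z)$ for every inequality $f$ of the cell. Therefore
\begin{equation}\label{eq:stable}
z\text{ stable},\quad z'\text{ Boolean},\quad\kappa_{\Gamma(z)}(z'-z)\ge e^{-\sqrt r}
\quad\Longrightarrow\quad\Gamma(z')=\Gamma(z).
\end{equation}

For a fixed type $\Gamma$, define
\[
P_\Gamma(u)=\E\,\kappa_\Gamma\Big(\sum_{i=1}^u(\xi_i-\xi_i')\Big).
\]
The expectation is over $u$ independent uniform gadgets and two independent uniform even states $\xi_i,\xi_i'$ of each. Call $\Gamma$ \emph{wide} if $P_\Gamma(r^2)\ge r^{-35k}$.

\begin{lem}\label{lem:wide}
With probability $1-o(1)$, the point $x$ is Boolean and $\Gamma(x)$ is wide.
\end{lem}
\begin{proof}
Split the gadgets into $q$ \emph{blocks} of $r^2$ gadgets each, and let $X_i$ be the sum of the states $\xi$ in block $i$. Until the last step of the proof we condition on the gadgets, so the $X_i$ are independent. A \emph{box} is an event $R=R_1\times\dots\times R_q$ of positive probability, where $R_i$ is a set of values of $X_i$. The blocks remain independent conditioned on a box. Put $\eta=r^{-2}$.

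\medskip\noindent\emph{Refining a box.}
For a box $R$ and an inequality $f$, let $\tau=\tau(f,R)$ be the least $\tau\ge0$ such that
\[
\frac1q\sum_{i=1}^q\Pr\big[\,|b_f\cdot(X_i-X_i')|>\tau\,\big]\le\eta ,
\]
where $X_i,X_i'$ are independent copies conditioned on $R_i$. If $\tau>0$, we \emph{refine $R$ by $f$} by splitting each $R_i$ according to the value of $\lfloor q\,b_f\cdot X_i/\tau\rfloor$. Let $R'$ be the resulting sub-box that contains $(X_1,\dots,X_q)$. Call the refinement \emph{close} if $|f(x)|\le r^3\tau$ at some point of $R'$. Call block $i$ \emph{small} if $\Pr[R_i'\mid R_i]<\eta/(3q)$. We claim that, conditioned on $R$,
\begin{align}
\Pr[\text{the refinement is close}]&=O(r^{-3}),\label{eq:close}\\
\Pr[\text{more than $4\eta q$ blocks are small}]&\le e^{-2\eta q/3}.\label{eq:small}
\end{align}

For \eqref{eq:close}, note that $f(x)$ varies by at most $\tau$ on $R'$. So closeness implies $|f(x)|\le(r^3+1)\tau$. Sample each $X_i$ by drawing two independent copies and keeping one at random. By the minimality of $\tau$, the expected number of blocks whose two copies differ by at least $\tau$ under $b_f$ is at least $\eta q=r^{12}$. Except with probability $e^{-r^{12}/8}$, there are at least $r^{12}/2$ such blocks. In that case $f(x)$ lies in any given interval of length $\tau$ with probability $O(r^{-6})$, by the Littlewood--Offord--Erd\H{o}s bound. Summing over $O(r^3)$ intervals gives \eqref{eq:close}.

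For \eqref{eq:small}, let $a_i=\Pr[|b_f\cdot(X_i-X_i')|>\tau]$. By averaging over $X_i'$, some interval of length $2\tau$ contains $b_f\cdot X_i$ with probability at least $1-a_i$. This interval meets at most $3q$ parts of the split of $R_i$. Hence block $i$ is small with probability at most $a_i+\eta$. These events are independent, and their probabilities sum to at most $2\eta q$. The Chernoff bound gives \eqref{eq:small}.

\medskip\noindent\emph{A greedy process.}
Suppose that $x$ is Boolean, and let $R$ initially be the whole space. While some inequality $f$ of the cell of $x$ satisfies $f(x)\le r^3\tau(f,R)$, refine $R$ by the first such $f$ and replace $R$ by $R'$. Since $f(x)>0$, each of these refinements is defined and is close.

Fix a cell and a sequence of $k$ of its inequalities. By \eqref{eq:close}, the successive refinements by this sequence are all defined and close with probability at most $(O(r^{-3}))^k$. There are at most $r^k\cdot r^k$ choices of the cell and the sequence. So, with probability $1-o(1)$, the process stops after fewer than $k$ steps. By the same union bound applied to \eqref{eq:small}, we may also assume that no step has more than $4\eta q$ small blocks.

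Let $R$ be the final box and let $\Gamma=\Gamma(x)$. At most $4k\eta q\le q/4$ blocks were ever small. Every other block satisfies $\Pr[R_i]\ge(\eta/3q)^k\ge r^{-17k}$.

Since the process has stopped, $\tau(f,R)<f(x)/r^3<2\sigma_f/r$ for each of the at most $r$ inequalities of the cell. Consider two independent copies conditioned on $R_i$, and the event that $|b_f\cdot(X_i-X_i')|\le2\sigma_f/r$ for all $f$. Averaged over $i$, this event fails with probability at most $r\eta=1/r$. So it has probability at least $1/2$ for all but $q/4$ blocks. When it occurs, $\kappa_\Gamma(X_i-X_i')\ge e^{-2/r}\ge1/2$.

Now let $Y_i^\Gamma=\E\,\kappa_\Gamma(X_i-X_i')$, for two independent copies that are \emph{not} conditioned on $R_i$. We have shown that
\begin{equation}\label{eq:half}
Y_i^\Gamma\ge w:=r^{-34k}/4\quad\text{for at least $q/2$ blocks $i$.}
\end{equation}

\medskip\noindent\emph{Averaging over the gadgets.}
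For a fixed type $\Gamma$, the number $Y_i^\Gamma$ depends only on the gadgets of block $i$. Over the choice of gadgets, these numbers are independent with mean $P_\Gamma(r^2)$. If $\Gamma$ is not wide, this mean is less than $w/100$. By Markov's inequality, \eqref{eq:half} then has probability at most $2^q100^{-q/2}=5^{-q}$. A union bound over the $2^{O(r\log r)}$ types finishes the proof.
\end{proof}

\subsection{Compensating for Odd States}

The next lemma is where the parity structure is used. An odd state is not a sum of even states, but twice any move is a short sum of differences of even states.

Fix a type $\Gamma$, and write $\kappa=\kappa_\Gamma$ and $P=P_\Gamma$. For $u\ge r$ and $s=t+2u$, let $d_s=\sum_{i\le s}(\zeta_i-\xi_i)$.

\begin{lem}\label{lem:fourier}
The function $P$ is non-increasing, and the following hold for every integer $u\ge r$ with $s\le m$.
\begin{itemize}
\item[(i)] $\E\,\kappa(d_s)\ge P(2^{15}u)-e^{-r}$.
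\item[(ii)] There is a function $M$ of the first $s$ gadgets with $\E M^2\le P(u)^2$ such that, for all values of these gadgets and their states,
\[
\E_{\xi_1,\dots,\xi_s}\kappa(d_s)\le M\qquad\text{and}\qquad\E_{\zeta_1,\dots,\zeta_s}\kappa(d_s)\le M .
\]
\end{itemize}
\end{lem}
\begin{proof}
Let $\theta=\sum_f\gamma_fb_f/\sigma_f$, where the $\gamma_f$ are independent standard Gaussians. Then $\kappa(d)=\E_\theta\,e^{\mathrm i\theta\cdot d}$.

Consider a gadget $g$, and let $c=\frac12\sum_lp_l$ be its center. Let $\chi_g(\theta)$ and $\chi_g'(\theta)$ be the averages of $e^{\mathrm i\theta\cdot(\xi-c)}$ over its even states and over its odd states $\xi$, respectively. Complementing $\omega\in\{0,1\}^4$ preserves parity, so both sets of states are symmetric about $c$. Hence $\chi_g$ and $\chi_g'$ are real. Define
\[
\alpha(\theta)=\E_g\,\chi_g(\theta)^2\in[0,1],\qquad\beta(\theta)=\E_g\,\chi_g(\theta)\chi_g'(\theta).
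\]
By independence,
\[
P(u)=\E_\theta\,\alpha(\theta)^u,\qquad\E\,\kappa(d_s)=\E_\theta\,\beta(\theta)^t\alpha(\theta)^{2u}.
\]
In particular, $P$ is non-increasing.

(i) For $l\ne l'$ we have $2p_l=(p_l+p_{l'})+(p_l-p_{l'})$, and each vector $\pm p_l\pm p_{l'}$ is a difference of two even states. So for any two states $\zeta,\xi$ of $g$, the vector $2(\zeta-\xi)$ is a sum of at most $8$ differences of even states.

Now $1-\chi_g(\theta)^2$ is the average of $1-\cos(\theta\cdot d)$ over the $64$ differences $d$ of even states. So each of these terms is at most $64(1-\chi_g(\theta)^2)$. We also have $1-\cos(a_1+\dots+a_8)\le8\sum_h(1-\cos a_h)$. Together these give
\[
1-\cos\big(2\theta\cdot(\zeta-\xi)\big)\le2^{12}\big(1-\chi_g(\theta)^2\big).
\]
Replace $\theta$ by $\theta/2$, and average over the states and over $g$. Writing $\delta=1-\alpha(\theta/2)$, we obtain
\[
\alpha(\theta)\ge1-2^{12}\delta\qquad\text{and}\qquad\beta(\theta)\ge1-2^{12}\delta .
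\]

If $\delta\le2^{-13}$, then $1-2^{12}\delta\ge e^{-2^{13}\delta}\ge(1-\delta)^{2^{13}}$. If $\delta>2^{-13}$, then $(1-\delta)^{2^{13}s}\le e^{-s}$, while $\beta^t\alpha^{2u}\ge0$ because $t$ is even. In both cases,
\[
\beta(\theta)^t\alpha(\theta)^{2u}\ge\alpha(\theta/2)^{2^{13}s}-e^{-s}.
\]
For any $u'$, the expectation $\E_\theta\,\alpha(\theta/2)^{u'}$ is given by the definition of $P(u')$ with $\kappa(d/2)$ in place of $\kappa(d)$. Since $\kappa(d/2)\ge\kappa(d)$, it is at least $P(u')$. As $r\le s\le4u$, part (i) follows.

(ii) Let $g_i$ be the $i$th gadget, and put $M=\E_\theta\prod_{t<i\le s}|\chi_{g_i}(\theta)|$. For $t<i\le s$, both $\xi_i$ and $\zeta_i$ are uniform even states. So the two stated bounds follow from $\kappa(d)=\E_\theta\,e^{\mathrm i\theta\cdot d}$ by averaging over the states and taking absolute values. Finally, let $\theta'$ be an independent copy of $\theta$. By Cauchy--Schwarz,
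\[
\E M^2=\E_{\theta,\theta'}\big(\E_g|\chi_g(\theta)\chi_g(\theta')|\big)^{2u}\le\E_{\theta,\theta'}\,\alpha(\theta)^u\alpha(\theta')^u=P(u)^2.\qedhere
\]
\end{proof}

\subsection{Completing the Proof}

\begin{proof}[Proof of Theorem~\ref{thm:partition}]
Put $\rho=r^{-1/10}$ and $L=4/\rho$.

\medskip\noindent\emph{Choosing a scale for each type.}
Let $J=\lfloor(\log r)/15\rfloor\ge(\log r)/16$, and let $u_j=2^{15j}r$. Then $u_J\le r^2$. For a wide type $\Gamma$ we have
\[
1\ge P_\Gamma(u_0)\ge\dots\ge P_\Gamma(u_J)\ge r^{-35k}.
\]
So some $j<J$ satisfies
\[
P_\Gamma(u_{j+1})/P_\Gamma(u_j)\ge r^{-35k/J}\ge2^{-560k}\ge\rho .
\]
Fix such a $j$. Put $s=s(\Gamma)=t+2u_j\le r^2$ and $\pi_\Gamma=P_\Gamma(u_j)\ge r^{-35k}$. Let $M_\Gamma$ be given by Lemma~\ref{lem:fourier} with $u=u_j$. Define
\[
h_\Gamma=\one[M_\Gamma\le L\pi_\Gamma]\cdot\frac{\E_{\zeta_1,\dots,\zeta_s}\kappa_\Gamma(d_s)}{\pi_\Gamma}.
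\]
This is a function of the gadgets and the states $\xi_i$ of the first block. By Lemma~\ref{lem:fourier}(ii), it takes values in $[0,L]$. By both parts of that lemma,
\begin{equation}\label{eq:h}
\E\,h_\Gamma\ge\rho-\frac{e^{-r}}{\pi_\Gamma}-\frac{\E\big[M_\Gamma\one[M_\Gamma>L\pi_\Gamma]\big]}{\pi_\Gamma}\ge\rho-o(\rho)-\frac1L\ge\frac\rho2 .
\end{equation}

Let $\Gamma^*=\Gamma(x)$ if there is no collision, $x$ is stable, and $\Gamma(x)$ is wide. Otherwise let $\Gamma^*=\bot$, and put $h_\bot=0$. By Lemma~\ref{lem:wide} and the choice of $\varphi$, we have $\Pr[\Gamma^*\ne\bot]=1-o(1)$. We estimate $W=\E\,h_{\Gamma^*}$ in two ways.

\medskip\noindent\emph{A lower bound on $W$.}
The $q$ blocks, each consisting of its gadgets and their states $\xi_i$, are independent and identically distributed. The variable $\Gamma^*$ is a symmetric function of them, with entropy $O(r\log r)$. Its mutual information with the first block is therefore $O(r\log r/q)$. By Pinsker's inequality, the joint law of $\Gamma^*$ and the first block is within total variation distance $r^{-6}$ of the product of the two marginals. Using \eqref{eq:h},
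\[
W\ge(1-o(1))\rho/2-Lr^{-6}\ge\rho/3 .
\]

\medskip\noindent\emph{An upper bound on $W$.}
For a wide type $\Gamma$, let $y_\Gamma=x+d_{s(\Gamma)}$. This point uses the states $\zeta_i$ for $i\le s(\Gamma)$, and the states $\xi_i$ for larger $i$. Since $s(\Gamma)\ge t$, it has the same joint law with the gadgets as $y$ does. By definition,
\[
W=\sum_\Gamma\frac1{\pi_\Gamma}\,\E\Big[\one[\Gamma^*=\Gamma]\;\one[M_\Gamma\le L\pi_\Gamma]\;\kappa_\Gamma(y_\Gamma-x)\Big].
\]
We may restrict the sum to wide types whose cell is labelled $v$, because $x$ violates no other vertex.

Outcomes with $\kappa_\Gamma(y_\Gamma-x)<e^{-\sqrt r}$ contribute at most $r^{35k}e^{-\sqrt r}=o(\rho)$ in total. On the remaining outcomes, \eqref{eq:stable} shows that $\Gamma^*=\Gamma$ implies the event
\[
\mathcal A_\Gamma=\{\text{there is no collision, and }\Gamma(y_\Gamma)=\Gamma\}.
\]
Replace $\one[\Gamma^*=\Gamma]$ by $\one[\mathcal A_\Gamma]$. Neither $\mathcal A_\Gamma$ nor $M_\Gamma$ depends on $\xi_1,\dots,\xi_{s(\Gamma)}$, so we can average over these states first. Lemma~\ref{lem:fourier}(ii) then bounds the term for $\Gamma$ by $L\Pr[\mathcal A_\Gamma]$. Since $y_\Gamma$ is distributed as $y$, and $y$ has only one type,
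\[
W\le o(\rho)+L\sum_\Gamma\Pr[\text{there is no collision, and }\Gamma(y)=\Gamma]\le o(\rho)+L\Pr[\mathcal H].
\]

The two bounds give $\Pr[\mathcal H]\ge\rho/(4L)=r^{-1/5}/16$. All estimates were uniform in $v$ and $x^0$, so this also holds when they are random. It contradicts Lemma~\ref{lem:hide}, since $t=2r$. Hence every $(S,r)$-partition has $S>r^k=n^{\Omega(\log n)}$.
\end{proof}

\section{A Linear Lower Bound on Depth}\label{sec:linear}

To avoid losing logarithms, we work directly with the real communication model of Kraj\'i\v cek~\cite{Kra}.

\begin{realcc}
Alice holds $x$ and Bob holds $y$. In each round, each of them chooses a real number, depending on their own input and on the previous answers. Both are then told whether Alice's number is the larger. The answers must determine a clause that $(x,y)$ falsifies.
\end{realcc}

One round evaluates any linear inequality, so a threshold decision tree of depth $d$ gives a protocol with $d$ rounds. Let $\mu$ be the uniform measure on inputs. The next lemma is essentially the partition argument of~\cite{CLV}; we include a proof for completeness.

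\begin{lem}\label{lem:area}
Let $1/2<p\le1$ and $C_p=2/(1-2^{1-2p})$. For every real protocol with $d$ rounds, the inputs can be partitioned into rectangles $R$, each with a single transcript, such that $\sum_R\mu(R)^p\le C_p^{\,d}$.
\end{lem}
\begin{proof}
By induction, it suffices to handle one round on a rectangle $A\times B$ whose inputs share the transcript so far. Sort $A$ by Alice's number. For each $y\in B$, the answer splits $A$ into a prefix and a suffix. The binary expansion of the length of the prefix decomposes it into dyadic intervals, with at most one interval of each length.

For a dyadic interval $I$, let $B_I$ be the set of $y$ whose decomposition uses $I$. There are at most $|A|/2^i$ intervals of length $2^i$, and their sets $B_I$ are disjoint. By concavity,
\[
\sum_{|I|=2^i}(|I||B_I|)^p\le2^{ip}\Big(\frac{|A|}{2^i}\Big)^{1-p}|B|^p=(|A||B|)^p\Big(\frac{2^i}{|A|}\Big)^{2p-1}.
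\]
Sum over all $i$ with $2^i\le|A|$, and treat the suffixes in the same way. The resulting rectangles partition $A\times B$, and the sum of the $p$th powers of their areas is at most $C_p(|A||B|)^p$.
\end{proof}

Take a family of constant-degree expanders $(V,E)$ with $m=|V|$ vertices. Thus, for a constant $h>0$, the set $\partial U$ of edges leaving $U$ satisfies $|\partial U|\ge h|U|$ whenever $|U|\le m/2$. Put $b=\lceil16/h\rceil$. In a Tseitin formula on this graph, replace the variable of each edge $e$ by
\[
g_e=x_{e,0}\oplus\bigoplus_{i=1}^bx_{e,i}\,y_{e,i}.
\]
Alice holds the $x$-variables and Bob holds the $y$-variables. The resulting CNF formula $F$ has constant width, $O(m)$ clauses, and $N_0=(2b+1)|E|=\Theta(m)$ variables.

\begin{lem}\label{lem:disc}
If rectangles $R$ partition the inputs of $F$, and each of them violates some fixed vertex throughout, then $\sum_R\sqrt{\mu(R)}\ge2^m$ for all large $m$.
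\end{lem}
\begin{proof}
Let $\psi_v$ be $1$ if the equation of $v$ holds and $-1$ otherwise. For $U\subseteq V$, let
\[
\psi_U=\prod_{v\in U}\psi_v=\pm\prod_{e\in\partial U}(-1)^{g_e}.
\]
Put $w=\lfloor m/2\rfloor\ge m/4$ and $\Phi=\sum_{|U|\le w}\psi_U$. The bits $g_e$ are independent and uniform, and $\partial U\ne\emptyset$ when $0<|U|\le w$. Hence $\E\,\Phi=1$.

Suppose that $v$ is violated throughout $R$. On $R$, the terms of $U$ and $U\cup\{v\}$ cancel whenever $v\notin U$ and $|U|<w$. What remains of $\Phi$ is a sum of at most $2^m$ terms $\psi_U$ with $|U|=w$.

The $2^{b+1}\times2^b$ matrix $(-1)^{g_e}$ has orthogonal columns. So its spectral norm is $2^{-b/2}$ times the square root of its number of entries. Spectral norms multiply under tensor products, and therefore, for $|U|=w$,
\[
\big|\E[\psi_U\one_R]\big|\le2^{-b|\partial U|/2}\sqrt{\mu(R)}\le2^{-2m}\sqrt{\mu(R)} .
\]
It follows that $1=\sum_R\E[\Phi\one_R]\le2^{-m}\sum_R\sqrt{\mu(R)}$.
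\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Choose a constant $0<\gamma\le1/2$ with $\gamma N_0\le m/2$, and let $p=1/2+\gamma$. Apply Lemma~\ref{lem:area} to a protocol for $F$ with $d$ rounds. Each rectangle falsifies a fixed clause, and so violates a fixed vertex. Every nonempty rectangle has $\mu(R)\ge2^{-N_0}$, so $\sqrt{\mu(R)}\le2^{m/2}\mu(R)^p$. Lemma~\ref{lem:disc} now gives
\[
2^m\le\sum_R\sqrt{\mu(R)}\le2^{m/2}\,C_p^{\,d}.
\]
Since $C_p$ is a constant, $d=\Omega(m)$.

It remains to reduce the width to three. Write each clause $C$ of $F$ as $C_A\vee C_B$, according to who holds its literals. Give Alice a constant number of new variables, constrained by clauses of width at most three, so that one of them, $a_C$, equals $C_A$. Do the same for Bob to obtain $b_C$. Replace $C$ by $a_C\vee b_C$.

The new formula is an unsatisfiable $3$-CNF with $N=\Theta(m)$ variables and $O(N)$ clauses. Each player can set their own new variables correctly without communication. After that, only clauses $a_C\vee b_C$ for which $C$ is false can be falsified. So the new formula also requires $\Omega(N)$ rounds. The bounds for $\SP$ and tree-like $\CP$ follow from Lemma~\ref{lem:trees}.
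\end{proof}

\section{Conclusion}\label{sec:conclusion}

We have determined, up to constant factors, the $\SP$ depth of the Tseitin formula on the torus and the worst-case $\SP$ depth of $3$-CNF formulas. Several questions remain.
\begin{enumerate}
\item Does $\Ts_n$ require $\SP$ size $n^{\Omega(\log n)}$ with no restriction on the proof? We expect so, but have not proved it. Theorem~\ref{thm:partition} does not extend to arbitrary $D$: classifying assignments by their first falsified clause gives an $(8n^2,8n^2)$-partition. A proof would have to use more than the partition of the Boolean cube, for instance the fact that each leaf has no \emph{real} solutions.
\item Does tree-like $\CP$ require exponential length for Tseitin formulas? An argument that passes only through the depth of threshold decision trees cannot improve on $n^{\Omega(\log n)}$, because of the upper bound in~\cite{BFI}.
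\item Does every bounded-degree graph of treewidth $w$ require $\SP$ depth $\Omega(\log^2w)$? Our proof uses the torus to route many edge-disjoint gadgets between random terminals.
\item Do the formulas of Theorem~\ref{thm:linear} require $\SP$ size $2^{\Omega(N)}$?
\end{enumerate}

\begin{thebibliography}{99}\small
\bibitem{BFI} P.~Beame, N.~Fleming, R.~Impagliazzo, A.~Kolokolova, D.~Pankratov, T.~Pitassi, R.~Robere. Stabbing planes. \emph{ITCS}, 2018. arXiv:1710.03219.
\bibitem{CLV} A.~Chattopadhyay, S.~Lovett, M.~Vinyals. Equality alone does not simulate randomness. \emph{CCC}, 2019.
\bibitem{DT} D.~Dadush, S.~Tiwari. On the complexity of branching proofs. \emph{CCC}, 2020.
\bibitem{DGGM} S.~Dantchev, N.~Galesi, A.~Ghani, B.~Martin. Depth lower bounds in Stabbing Planes for combinatorial principles. \emph{Log.\ Methods Comput.\ Sci.}\ 20(1), 2024.
\bibitem{Erd} P.~Erd\H{o}s. On a lemma of Littlewood and Offord. \emph{Bull.\ AMS} 51, 1945.
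\bibitem{FGI} N.~Fleming, M.~G\"o\"os, R.~Impagliazzo, T.~Pitassi, R.~Robere, L.-Y.~Tan, A.~Wigderson. On the power and limitations of branch and cut. \emph{CCC}, 2021.
\bibitem{GPf} M.~Gl\"aser, M.~Pfetsch. Sub-exponential lower bounds for branch-and-bound with general disjunctions via interpolation. \emph{SODA}, 2024.
\bibitem{GJW} M.~G\"o\"os, R.~Jain, T.~Watson. Extension complexity of independent set polytopes. \emph{SIAM J.\ Comput.}\ 47, 2018.
\bibitem{GP} M.~G\"o\"os, T.~Pitassi. Communication lower bounds via critical block sensitivity. \emph{SIAM J.\ Comput.}\ 47, 2018.
\bibitem{GMT} B.~Green, F.~Manners, T.~Tao. Sumsets and entropy revisited. Preprint, 2023.
\bibitem{Gri} D.~Grigoriev. Linear lower bound on degrees of Positivstellensatz calculus proofs for the parity. \emph{Theoret.\ Comput.\ Sci.}\ 259, 2001.
\bibitem{Hal} G.~Hal\'asz. Estimates for the concentration function of combinatorial number theory and probability. \emph{Period.\ Math.\ Hungar.}\ 8, 1977.
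\bibitem{IPU} R.~Impagliazzo, T.~Pitassi, A.~Urquhart. Upper and lower bounds for tree-like cutting planes proofs. \emph{LICS}, 1994.
\bibitem{Kra} J.~Kraj\'i\v cek. Interpolation by a game. \emph{Math.\ Log.\ Q.}\ 44, 1998.
\bibitem{Mur} S.~Muroga. \emph{Threshold Logic and Its Applications}. Wiley, 1971.
\bibitem{PR} T.~Pitassi, R.~Robere. Strongly exponential lower bounds for monotone computation. \emph{STOC}, 2017.
\bibitem{Raz} A.~Razborov. On the distributional complexity of disjointness. \emph{Theoret.\ Comput.\ Sci.}\ 106, 1992.
\bibitem{RSSY} A.~Riazanov, A.~Sofronova, D.~Sokolov, W.~Yuan. Searching for falsified clause in random $(\log n)$-CNFs is hard for randomized communication. arXiv:2507.12124, 2025.
\bibitem{She} A.~Sherstov. The pattern matrix method. \emph{SIAM J.\ Comput.}\ 40, 2011.
\bibitem{TV} T.~Tao, V.~Vu. Inverse Littlewood--Offord theorems and the condition number of random discrete matrices. \emph{Ann.\ of Math.}\ 169, 2009.
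\end{thebibliography}

\end{document}
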